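\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\N}{N}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
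\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{Central $L$-values of torsion classes and linking numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homology of a Bianchi orbifold carries Hecke eigenclasses modulo $p$ that do not come from automorphic forms. Such a class has no $L$-function, but modular symbols give it twisted central $L$-values in a finite field. We prove Waldspurger's formula for these torsion classes, as an identity between linking numbers. Under multiplicity one, it says that the product of two quadratic twists is the square of a sum over closed geodesics. The geodesics may also lie on a compact quaternionic orbifold. This gives a Hecke-equivariant Jacquet--Langlands transfer for torsion classes of multiplicity one whose $L$-values do not vanish.
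\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Since Dirichlet's class number formula, special values of $L$-functions have been tied to classes of binary quadratic forms. For a weight two newform $f$ of level $N$, the tie is the formula of Waldspurger \cite{Waldspurger}, made explicit by Kohnen \cite{Kohnen} and Popa \cite{Popa}. Let $D_1,D_2$ be distinct coprime positive fundamental discriminants such that the primes dividing $N$ split in $\Q(\sqrt{D_1D_2})$, and let $\omega=2\pi if(z)\,dz$. Then
\begin{equation}\label{eq:classical}
\Big|\sum_{Q}\chi_{D_1}(Q)\int_{C_Q}\omega\Big|^2=\prod_{i=1}^2\ \sum_{a\bmod D_i}\chi_{D_i}(a)\int_{a/D_i}^{i\infty}\omega .
\end{equation}
On the left, $Q$ runs through classes of Heegner forms of discriminant $D_1D_2$ and $C_Q$ is the associated closed geodesic. The factors on the right are $\pm\sqrt{D_i}\,L(f\otimes\chi_{D_i},1)$. Formulas of this kind lie behind Tunnell's theorem on congruent numbers \cite{Tunnell}. They also underlie the vanishing criteria of Ehlen, Guerzhoy, Kane and Rolen \cite{EGKR}, extended in \cite{MMRW,Dombrowsky}, where the geodesic sum is read off from intersection numbers.

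One can view \eqref{eq:classical} as a quadratic relation among the values of a Hecke eigenclass on three cycles. The same cycles exist over an imaginary quadratic field. There, however, eigenclasses of characteristic zero appear to be scarce, while the torsion in homology is large \cite{BV,Sengun}. Scholze \cite{Scholze} attached Galois representations to the torsion eigenclasses. They have no automorphic representation and no $L$-function, so the proofs of \eqref{eq:classical} do not apply to them. Here we show that the formula holds for them all the same.

We need some notation to state this. Let $F\subset\C$ be an imaginary quadratic field with integers $\OO$, let $\fn\subseteq\OO$ be a non-zero ideal, and let $Y$ be the Bianchi orbifold for $\PGL_2$ of level $\Gamma_0(\fn)$. Let $\chi_1,\chi_2$ be Hecke characters of $F$ of order at most two, with conductors $\fc_1,\fc_2$, and let $K/F$ be the extension cut out by $\eta=\chi_1\chi_2$. We call the pair \emph{good} for $\fn$ if the following hold.
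\begin{enumerate}[leftmargin=*,label={\rm(\arabic*)}]
\item The ideals $\fc_1$, $\fc_2$, $2\fn$ are pairwise coprime, and $\fc_1\fc_2\neq\OO$.
\item We have $\fn=\fn^+\fn^-$, where the primes dividing $\fn^+$ split in $K$, and $\fn^-$ is a product of an even number of distinct primes inert in $K$.
\end{enumerate}
Let $B$ be the quaternion algebra over $F$ of discriminant $\fn^-$, and let $Y_B$ be its hyperbolic $3$-orbifold of level $\fn^+$. Thus $Y_B=Y$ if $\fn^-=\OO$, and $Y_B$ is compact otherwise.

In Section \ref{sec:cycles} we define modular symbols $Z_{\chi_1},Z_{\chi_2}$ on $Y$. If $F$ has class number one and $\chi$ has conductor $(c)$, then
\[
Z_\chi=\frac1{|\OO^\times|}\sum_{a\in(\OO/c)^\times}\chi(a)\,\{a/c,\infty\}.
\]
We also define a cycle $Z_K$ on $Y_B$, the sum of the closed geodesics attached to $\OO_K$ weighted by the genus character. It is the analogue of $\sum_Q\chi_{D_1}(Q)C_Q$.

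Fix a prime $p\ge5$. All homology has coefficients in $\Lambda=\Z_{(p)}$. Let $S$ be a finite set of primes containing those that divide $p\fn\fc_1\fc_2$, and let $\TT=\Lambda[T_\fq:\fq\notin S]$. A maximal ideal $\fm\ni p$ of $\TT$ is \emph{non-Eisenstein} if, for every non-zero ideal $\ff$, there are infinitely many primes $\fq=(\pi)$ with $\pi\equiv1\pmod\ff$ and $T_\fq-2\notin\fm$. For such $\fm$, our three cycles have classes $z_{\chi_1},z_{\chi_2}\in H_1(Y)_\fm$ and $z_K\in H_1(Y_B)_\fm$. When these groups are finite, they carry perfect linking forms $\lk$ with values in $\Q/\Lambda$.

\begin{theorem}\label{main}
Let $(\chi_1,\chi_2)$ be good for $\fn$, and let $\fm$ be a non-Eisenstein maximal ideal such that $H_1(Y)_\fm$ is finite. Then $H_1(Y_B)_\fm$ is finite, and
\[
\lk_{Y_B}(t\,z_K,\;z_K)=\lk_Y(t\,z_{\chi_1},\;z_{\chi_2})\qquad\text{for all }t\in\TT .
\]
\end{theorem}

The idea of the proof is as follows. A torsion cycle is invisible to harmonic forms, but its linking numbers are given by a Gauss integral, which involves only the non-zero spectrum of the Laplacian. After smoothing, this integral unfolds into a sum over pairs of geodesics, and each pair contributes a universal function of its cross-ratio (Proposition \ref{prop:unfold}). The weighted number of pairs with a given cross-ratio is a product of counts in Bruhat--Tits trees, and it is the same for the two sides of the theorem (Proposition \ref{prop:global}). Two difficulties remain. The cycle $Z_K$ is paired with itself, and the modular symbols run into the same cusps. In neither case is the Gauss integral a linking number. We remove both defects with Hecke operators that are invertible at $\fm$.

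\begin{remarks}\
\begin{enumerate}[leftmargin=*,label={\rm(\arabic*)}]
\item The comparison of double cosets is that of Jacquet's relative trace formula \cite{Jacquet}. We redo the local calculations because we need them integrally and with exact signs.
\item The use of the non-zero spectrum to compare torsion on $Y$ and $Y_B$ is due to Calegari and Venkatesh \cite{CV}. They use analytic torsion, which relates the orders of the groups but does not follow individual Hecke eigenvalues. Linking numbers were expressed through the heat kernel by Harris \cite{Harris}, and those of arithmetic geodesics were related to Siegel modular forms by Christensen \cite{Christensen}. We know of no earlier formula of Waldspurger type for torsion classes.
\end{enumerate}
\end{remarks}

To recover the shape of \eqref{eq:classical}, let $k$ be a finite field of characteristic $p$, and let $\varphi\colon H_1(Y)\to k$ be a non-zero eigenclass for almost all $T_\fq$. We call $\varphi$ a \emph{simple torsion class} if, for all large $S$, its maximal ideal $\fm$ is non-Eisenstein and $H_1(Y)_\fm$ is a finite cyclic $\TT$-module. For example, this holds if $\fm$ is non-Eisenstein and does not lift to characteristic zero, and $p^2$ does not divide the order of the torsion in $H_1(Y)$. We use the same term on $Y_B$. A simple torsion class factors through $H_1(Y)_\fm$, and we define its \emph{twisted central $L$-values} by
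\[
L(\varphi,\chi):=\varphi(z_\chi)\in k .
\]

\begin{corollary}\label{cor:square}
Let $\varphi$ be a simple torsion class on $Y$, and let $(\chi_1,\chi_2)$ be good for $\fn$ with $\fn^-=\OO$. Then
\[
\varphi(z_K)^2=L(\varphi,\chi_1)\,L(\varphi,\chi_2).
\]
In particular, if $L(\varphi,\chi_1)\neq0$, then $L(\varphi,\chi_2)/L(\varphi,\chi_1)$ is a square in $k$, and it vanishes exactly when $\varphi(z_K)=0$.
\end{corollary}

When $\fn^-\ne\OO$, the two sides of Theorem \ref{main} live on incommensurable orbifolds. The theorem then moves Hecke eigenvalues between them, as predicted in \cite{CV}.

\begin{corollary}\label{cor:JL}
Let $(\chi_1,\chi_2)$ be good for $\fn$, and let $S$ be large.
\begin{enumerate}[leftmargin=*,label={\rm(\arabic*)}]
\item Let $\varphi$ be a simple torsion class on $Y$ with $L(\varphi,\chi_1)L(\varphi,\chi_2)\neq0$. Then $H_1(Y)_\fm$ is a subquotient of the $\TT$-module $H_1(Y_B)_\fm$. In particular, $Y_B$ carries a torsion eigenclass with the eigenvalues of $\varphi$.
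\item Let $\psi$ be a simple torsion class on $Y_B$ with $\psi(z_K)\ne0$. Then $Y$ carries an eigenclass with the eigenvalues $a_\fq$ of $\psi$. Hence there is a continuous semisimple representation $\rho\colon\operatorname{Gal}(\overline F/F)\to\GL_2(\overline k)$ with $\operatorname{tr}\rho(\operatorname{Frob}_\fq)=a_\fq$ for almost all $\fq$.
\end{enumerate}
\end{corollary}

\begin{remark}
For a given class and pair of characters, the non-vanishing in Corollary \ref{cor:JL} can be tested by a finite computation. We do not prove that a suitable pair always exists, so we do not obtain the full torsion Jacquet--Langlands correspondence. Theorem \ref{main} itself needs neither non-vanishing nor multiplicity one.
\end{remark}

Section \ref{sec:prelim} introduces the cycles and the linking form and describes the Hecke operators near the cusps. Section \ref{sec:gauss} treats the Gauss integrals. Section \ref{sec:proofs} contains the local computations and the proofs of Theorem \ref{main} and its corollaries.

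\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}
Let $\HH=\{(z,r):z\in\C,\ r>0\}$ be hyperbolic $3$-space, and let $\ell_0$ be the oriented geodesic from $0$ to $\infty$. We treat two settings in parallel.

In the \emph{split setting}, $G=\PGL_2$, $T$ is the diagonal torus, and $U\subset G(\A_f)$ is the image of the matrices in $\GL_2(\widehat\OO)$ that are upper triangular modulo $\fn$.

In the \emph{quaternionic setting}, we fix an embedding $K\subset B$ and an Eichler order $R\supset\OO_K$ of level $\fn^+$. These exist because the pair is good. Then $G=B^\times/F^\times$, $T=K^\times/F^\times$, and $U$ is the image of $\widehat R^\times$. We fix a $\C$-algebra isomorphism $B\otimes_F\C\cong M_2(\C)$ that makes $K$ diagonal.

In both settings $T$ preserves $\ell_0$. Put $\XX=G(\A_f)/U$ and
\[
M=G(F)\backslash(\HH\times\XX).
\]
This oriented orbifold is $Y$ in the first setting and $Y_B$ in the second. If $\fn^-=\OO$, then the two groups $U$ are conjugate, and we use a conjugation to identify $Y_B$ with $Y$. An element of order $n$ in $G(F)$ forces $2\cos(2\pi/n)\in F$, so the orders of all isotropy groups are units in $\Lambda$. Hence $M$ satisfies Poincar\'e duality over $\Lambda$. Forms and currents on $M$ are $G(F)$-invariant forms and currents on $\HH\times\XX$.

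For $\fq\nmid\fn$, the factor $\XX_\fq$ of $\XX$ is the vertex set of a tree, and $T_\fq$ is the sum over neighbours. It is self-adjoint and commutes with $G(\A_f)$.

\subsection{The cycles of a good pair}\label{sec:cycles}
Let $w\colon\XX\to\Lambda$ be $T(F)$-invariant and supported on finitely many $T(F)$-orbits. Its \emph{geodesic cycle} is
\[
Z(w)=\sum_{\gamma\in G(F)/T(F)}\ \sum_{x\in\XX}w(x)\,\gamma(\ell_0\times\{x\}).
\]
Weighting each orbit by the inverse order of its pointwise stabilizer in $T(F)$, we regard $Z=Z(w)$ as a $\Lambda$-chain on $M$. It consists of finitely many closed geodesics in the quaternionic setting, and of finitely many geodesics between cusps in the split setting. We write $\delta_Z$ for the closed current of degree two with $\int_M\omega\wedge\delta_Z=\int_Z\omega$. Note that $tZ(w)=Z(tw)$ for $t\in\TT$.

In the quaternionic setting, let $\Omega=\chi_1\circ\N=\chi_2\circ\N$ be the genus character of $T(\A_f)$. It is trivial on $T(F)$. It is also trivial on $T(\A_f)\cap U$, since one of the $\chi_i$ is unramified at each prime. Define $w_K(aU)=\Omega(a)$ for $a\in T(\A_f)$, extend by zero, and put $Z_K=Z(w_K)$.

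In the split setting, let $\chi$ have order at most two and conductor $\fc$ prime to $2\fn$, so that $\fc$ is squarefree. Let $\nu\in G(\A_f)$ be $\mat{\varpi_v}101$ at the primes $v\mid\fc$, where $\varpi_v$ is a uniformizer, and $1$ elsewhere. Define
\[
w_\chi\big(\mat a001\nu U\big)=\chi(a)\qquad(a\in\A_f^\times),
\]
extend by zero, and put $Z_\chi=Z(w_\chi)$. The functions $w_K$ and $w_\chi$ are products of local functions $w_{K,v}$ and $w_{\chi,v}$.

\subsection{Hecke operators at the cusps}
Let $M=Y$. Choose representatives $gU$ for the finitely many orbits of the upper triangular group of $\PGL_2(F)$ on $\XX$. The translations fixing $gU$ form a fractional ideal $L_g$. Let $E$ be the disjoint union of the tori $\C/L_g$. For large $r_0$, the space $E\times(r_0,\infty)$ covers a neighbourhood of the cusps, with degrees dividing $|\OO^\times|$. High in the cusps, a geodesic cycle is a combination of vertical lines over a divisor on $E$, which we call its \emph{divisor of ends}. This divisor is supported on torsion points.

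\begin{lemma}\label{lem:cusp}
There is a non-zero ideal $\ff_0$ with the following property. If $(\pi)$ is prime and $\pi\equiv1\pmod{\ff_0}$, then high in the cusps $T_\pi$ is the correspondence
\[
(z,r)\longmapsto(\pi z,|\pi|r)+\sum_{\pi z'=z}(z',r/|\pi|).
\]
Thus it acts on $E$ as $[\pi]_*+[\pi]^*$.
\end{lemma}
\begin{proof}
Take $\ff_0$ divisible enough, contained in all the $L_g$, and such that $g_v\in U_v$ for $v\nmid\ff_0$. The matrices $\gamma=\mat100\pi$ and $\gamma=\mat\pi j01$, with $j\in\ff_0/\pi\ff_0$, then lie in $gUg^{-1}$ at all primes other than $\pi$. So the points $\gamma gU$ are the neighbours of $gU$ at $\pi$. Moving them back to $gU$ by $\gamma^{-1}$ gives the formula.
\end{proof}

From now on $\fm$ is non-Eisenstein. We call $\pi$ \emph{auxiliary} if $(\pi)$ is a prime outside $S$, $\pi\equiv1\pmod{p\ff_0\fc_1\fc_2}$, and $T_\pi-2\notin\fm$. By Lemma \ref{lem:cusp}, $T_\pi$ acts on $H_0(E)$ by $1+\pi\bar\pi$. It acts on $H_1(E)$, and on constant $1$-forms, by $\pi+\bar\pi$. Both integers are congruent to $2$ modulo $p$.

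\subsection{The linking form}\label{sec:link}
Write $H_1^\BM$ for homology with locally finite chains. The operators $T_\pi-1-\pi\bar\pi$ and $T_\pi-\pi-\bar\pi$ lie outside $\fm$ and kill $H_0(E)$ and $H_1(E)$. The exact sequence of the boundary therefore gives $H_1(M)_\fm\cong H_1^\BM(M)_\fm$. This defines the classes $z_\chi$ and $z_K$.

Suppose that this group is finite. It is then identified with each of the submodules $H_1(M)[\fm^\infty]$ and $H_1^\BM(M)[\fm^\infty]$ of elements killed by a power of $\fm$. Poincar\'e duality gives a perfect pairing
\[
\lk\colon H_1^\BM(M)_{\rm tors}\times H_1(M)_{\rm tors}\to\Q/\Lambda
\]
for which $\TT$ is self-adjoint. It therefore restricts to a perfect pairing on $H_1(M)_\fm$.

We compute it as follows. Let $Z$ be a geodesic cycle with torsion class, and let $A$ be a current, smooth off $Z$, with $dA=\delta_Z$. Integrating $A$ over compact cycles that avoid $Z$ defines a homomorphism
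\[
[A]\colon H_1(M)\to\R/\Lambda,
\]
and $[tA](z)=[A](tz)$. If $mZ=\partial\Sigma$, then $A$ differs from $\pm\delta_\Sigma/m$ by a closed current, which has no periods on torsion classes. Hence, with one sign convention for all $M$,
\begin{equation}\label{eq:lk}
\lk([Z],z)=[A](z)\qquad\text{for }z\in H_1(M)_{\rm tors}.
\end{equation}

\section{Gauss integrals}\label{sec:gauss}

Let $\Delta=dd^*+d^*d$. Fix an even real Schwartz function $h$ with $h(0)=1$ whose Fourier transform is supported in $[-1,1]$. For $s>0$ put
\[
P_s=h(s\sqrt\Delta),\qquad Q_s=\frac{h'(s\sqrt\Delta)}{\sqrt\Delta},\qquad\text{so that}\quad\frac{\partial}{\partial s}P_s=\Delta Q_s.
\]
We use two standard facts about complete manifolds \cite{Chernoff,CGT}, which apply to $M$ through a finite cover. First, all powers of $\Delta$ are essentially self-adjoint on compactly supported forms. Second, by finite propagation speed, $P_s$ and $Q_s$ have smooth kernels supported within distance $s$ of the diagonal, and they are induced by the operators of the same name on $\HH$.

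For an oriented geodesic $\ell\subset\HH$, let $\theta_\ell$ be the angular $1$-form around $\ell$, normalized so that $d\theta_\ell=\delta_\ell$. The following symmetry is used several times.

\begin{lemma}\label{lem:reflect}
If a current of degree one on $\HH$ is negated by the reflection in a plane $\Pi$, then its images under $P_s$ and $Q_s$ restrict to zero on $\Pi$. This applies to $\theta_\ell$ and to $d^*\delta_\ell$ when $\ell\subset\Pi$.
\end{lemma}
\begin{proof}
The operators $P_s$, $Q_s$, $d$ and $d^*$ commute with all isometries. The reflection negates $\theta_\ell$ and is the identity on $\Pi$.
\end{proof}

\subsection{Unfolding}
Write an element of the quaternion algebra as $\gamma=\gamma^++\gamma^-$, where $\gamma^+$ lies in the quadratic algebra defining $T$ and $\gamma^-$ is orthogonal to it. Call $\gamma\in G$ \emph{regular} if both parts are invertible, and then put
\[
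y(\gamma)=-\N(\gamma^-)/\N(\gamma^+),\qquad\text{so that}\quad\N(\gamma)=\N(\gamma^+)\big(1-y(\gamma)\big).
\]
For the diagonal torus, $y\mat abcd=bc/ad$. The element $\gamma$ is regular exactly when $\ell_0$ and $\gamma\ell_0$ have no common endpoint, and $y(\gamma)$ is then the cross-ratio of the four endpoints.

By Hilbert's Theorem 90, $y$ separates the regular double cosets in $T\backslash G/T$, over $F$ and over each completion. In the split setting, every $y\ne0,1$ occurs, with representative $\gamma_y=\mat1y11$. If $B=K\oplus Kj$, the values that occur are the $y\neq1$ in $j^2\N(K^\times)$. For geodesic cycles $Z,Z'$ on $M$ and $y\in\C\setminus\{0,1\}$, define
\[
J_s(Z,Z')=\int_{Z'}Q_sd^*\delta_Z,\qquad k_s(y)=\int_{\gamma_y\ell_0}Q_sd^*\delta_{\ell_0}.
\]
The function $k_s$ does not depend on $M$. For functions on $\XX$ we write $\langle w,\gamma w'\rangle=\sum_xw(x)w'(\gamma^{-1}x)$.

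\begin{proposition}\label{prop:unfold}
The integrand of $J_s(Z,Z')$ has compact support on $Z'$, and
\[
J_s\big(Z(w),Z(w')\big)=\sum_{\gamma}\langle w,\gamma w'\rangle\,k_s(y(\gamma)),
\]
where $\gamma$ runs over the regular double cosets in $T(F)\backslash G(F)/T(F)$. All the sums have finitely many non-zero terms.
\end{proposition}
\begin{proof}
The form $Q_sd^*\delta_Z$ is a locally finite sum over the geodesics $\ell$ of $Z$. A geodesic $\ell'$ sharing an endpoint with $\ell$ lies in a plane with it, so by Lemma \ref{lem:reflect} the term of $\ell$ vanishes identically on $\ell'$. High in a cusp, all geodesics of $Z$ and $Z'$ are vertical and so share an endpoint. Hence pairs $(\ell,\ell')$ without a common endpoint come within distance $s$ only over a compact part of $M$, and those that do form finitely many $G(F)$-orbits. An element of $G(F)$ fixing such a pair of oriented geodesics fixes four points of $\mathbb P^1(\C)$, so it is trivial. We may therefore unfold the integral into a sum over orbits. These are represented by the pairs $(\ell_0\times\{x\},\gamma\ell_0\times\{x\})$, with weights $w(x)w'(\gamma^{-1}x)$. As $s$ is arbitrary, each sum $\langle w,\gamma w'\rangle$ is finite.
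\end{proof}

\subsection{Primitives}
Let $\mathcal H$ be the intersection of the domains of all powers of $\Delta$ on $L^2$-forms, with its Fr\'echet topology. Compactly supported forms are dense in $\mathcal H$, and $P_s,Q_s$ map the dual $\mathcal H'$ into $\mathcal H$. We call a current \emph{tame} if, high in the cusps, it is the pullback of a current on $E$ with no constant Fourier term. On a compact $M$, every current is tame.

\begin{lemma}\label{lem:tame}
A tame current $C$ lies in $\mathcal H'$. Its value on $\omega\in\mathcal H$ is the limit of $\int_M\beta\,C\wedge\omega$ as the cutoff function $\beta$, depending only on $r$, exhausts $M$.
\end{lemma}
\begin{proof}
Let $\Delta_E$ be the flat Laplacian of $E$. For large $n$ we have $C=\Delta_E^nC_n$ in the cusps, with $C_n$ continuous on $E$. In the hyperbolic metric, $|C_n|\ll r^2$ and $|\Delta_E^n\omega|\ll r^{-2n}\sum_{j\le2n}|\nabla^j\omega|$, and the volume element is $r^{-3}\,dr$ times that of $E$. Integrate by parts on each torus and apply Cauchy--Schwarz. The region $r>r_1$ then contributes
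\[
\ll r_1^{1-2n}\sum_{j\le2n}\|\nabla^j\omega\|_2\ll r_1^{1-2n}\|(1+\Delta)^n\omega\|_2 .
\]
The last step is the local elliptic estimate on $\HH$, integrated over $M$.
\end{proof}

For a divisor $\fd$ of degree zero on each component of $E$, let $\alpha_\fd$ be the unique coclosed current on $E$ with no constant term and $d\alpha_\fd=\delta_\fd$. It is the conjugate differential of the Green function of $\fd$. By uniqueness, $\fd\mapsto\alpha_\fd$ commutes with $[\pi]_*$ and $[\pi]^*$.

Let $Z=\sum c_\ell\,\ell$ be a geodesic cycle with divisor of ends $\fd$. A \emph{normal primitive} of $Z$ is a current $A$ with $dA=\delta_Z$ that has the following two properties.
\begin{enumerate}[leftmargin=*,label={\rm(\arabic*)}]
\item Near each point, $A-\sum c_\ell\theta_\ell$ is smooth, where the sum is over the geodesics through that point.
\item High in the cusps, $A$ is the pullback of $\alpha_\fd$ plus a constant $1$-form on $E$.
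\end{enumerate}

\begin{lemma}\label{lem:primitive}
Let $Z$ be a geodesic cycle with torsion class, and let $\pi$ be auxiliary. Then $(T_\pi-\pi-\bar\pi)Z$ has a tame normal primitive $A$ such that $[A]$ vanishes on the image of $H_1(E)$.
\end{lemma}
\begin{proof}
The current $\delta_Z$ is exact, so $\fd$ has degree zero on each torus. The local primitives $\sum c_\ell\theta_\ell$ and $\alpha_\fd$ differ by smooth forms on overlaps. Patch them with a partition of unity to a current $A_1$. Then $dA_1-\delta_Z$ is smooth, exact, and zero high in the cusps. Write it as $d\mu$ with $\mu$ smooth. High in the cusps $\mu$ is closed, so after subtracting an exact form we may assume that it is constant there. Now $A_0=A_1-\mu$ is a normal primitive of $Z$. Take $A=(T_\pi-\pi-\bar\pi)A_0$. This operator kills constant forms and $H_1(E)$, so $A$ has the stated properties.
\end{proof}

\subsection{Connection with linking numbers}
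Suppose that $Z$ and $Z'$ have no geodesic in common, and let $A$ be a normal primitive of $Z$. The cycles may cross at finitely many points. At a crossing, $\theta_\ell$ restricts to zero on the other geodesic. So the restriction of $A$ to $Z'$ extends smoothly over the crossings. It also vanishes high in the cusps, and thus $\int_{Z'}A$ is defined.

\begin{proposition}\label{prop:gauss}
Let $Z,Z'$ be geodesic cycles with no geodesic in common and with tame normal primitives $A,A'$. Then
\[
\int_{Z'}A=-\int_0^\infty J_s(Z,Z')\,ds .
\]
\end{proposition}
\begin{proof}
The currents $A$, $A'$, $\delta_Z$, $\delta_{Z'}$ are tame, so we may define
\[
I(s)=\int_MP_sA\wedge\delta_{Z'}.
\]
Since $\delta_{Z'}$ is closed, the term $dd^*$ of $\Delta$ does not contribute to the derivative. By Lemma \ref{lem:tame} and the compact support in Proposition \ref{prop:unfold},
\[
I'(s)=\int_MQ_sd^*dA\wedge\delta_{Z'}=J_s(Z,Z').
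\]
As $s\to\infty$, the spectral theorem shows that $P_sA$ tends in $\mathcal H$ to a harmonic $L^2$-form. This form is closed, so it pairs to zero with $\delta_{Z'}=dA'$. Hence $I(s)\to0$.

It remains to show that $I(s)\to\int_{Z'}A$ as $s\to0$. High in the cusps, $A=\alpha_\fd$. As this current is coclosed, its Fourier term of frequency $\xi\neq0$ is a function of $\langle\xi,z\rangle$ times the constant form orthogonal to $\xi$. That term is negated by the reflection in every vertical plane parallel to $\xi$. By Lemma \ref{lem:reflect}, $P_sA$ therefore vanishes on all vertical lines above a fixed height, for $s\le1$.

So only a compact part of $Z'$ matters. Near a point of a geodesic $\ell'$ in this part, $A$ is a smooth form $\mu$ plus multiples of the $\theta_\ell$ for the geodesics $\ell$ through that point. Each such $\ell$ lies in a plane with $\ell'$, so both $\theta_\ell$ and $P_s\theta_\ell$ vanish on $\ell'$. Since $P_s\mu\to\mu$ locally uniformly, the claim follows.
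\end{proof}

\begin{proposition}\label{prop:link}
Suppose that $H_1(M)_\fm$ is finite. Let $Z,Z''$ be geodesic cycles with classes in $H_1^\BM(M)[\fm^\infty]$ whose divisors of ends $\fd,\fd''$ have disjoint supports. Let $A$ be a tame normal primitive of $Z$ such that $[A]$ vanishes on the image of $H_1(E)$. Let $\pi$ be auxiliary, and suppose that $[\pi]$ fixes every point in the supports of $\fd$ and $\fd''$. If $Z'=(T_\pi-2)Z''$ has no geodesic in common with $Z$, then
\[
\int_{Z'}A\equiv\lk([Z],[Z'])\pmod\Lambda .
\]
\end{proposition}
\begin{proof}
The divisor $\fd''$ has degree zero on each torus. Cut $Z''$ off at a great height, and close it up there with a generic $1$-chain $\sigma$ on $E$. Apply $T_\pi-2$ to the resulting compact cycle, and call the outcome $z'$. Since $[\pi]_*\fd=\fd$, we have $[\pi]_*\alpha_\fd=\alpha_\fd$. Lemma \ref{lem:cusp} now gives
\[
\int_{z'}A-\int_{Z'}A=\int_{[\pi]_*\sigma+[\pi]^*\sigma-2\sigma}\alpha_\fd=\int_{[\pi]_*\sigma-\sigma}\alpha_\fd .
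\]
The chain $[\pi]_*\sigma-\sigma$ is closed because $[\pi]_*\fd''=\fd''$. So the last integral lies in $\Lambda$.

Pushing $z'$ off its crossings with $Z$ changes $\int_{z'}A$ by half-periods of the forms $c_\ell\theta_\ell$, with coefficients in $\Lambda$. These lie in $\Lambda$, as $p$ is odd. Thus $\int_{Z'}A\equiv[A](z')$. Finally, $z'$ maps to $[Z']$ in $H_1^\BM(M)$, so it differs from the corresponding element of $H_1(M)[\fm^\infty]$ by a class from $H_1(E)$. The result follows from \eqref{eq:lk}.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{cor:square} and \ref{cor:JL}}\label{sec:proofs}

\subsection{Computation of the local sums}
Let $v$ be a finite prime of $F$, and write $v$ also for its valuation. Let $t_v$ be a polynomial in $T_v$, with $t_v=1$ if $v\in S$. We use the same letters for characters and their local components. For $y\in F_v\setminus\{0,1\}$, put
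\begin{align*}
O'_v(y)&=\chi_1(1-y)\,\langle t_vw_{\chi_1,v},\,\gamma_yw_{\chi_2,v}\rangle,\\
O_v(y)&=\chi_1(\N\gamma)\,\langle t_vw_{K,v},\,\gamma w_{K,v}\rangle .
\end{align*}
In the second line $\gamma\in B_v^\times$ has $y(\gamma)=y$, and $O_v(y)=0$ if there is no such $\gamma$. The choice of $\gamma$ does not matter, because $w_{K,v}$ transforms by $\chi_1\circ\N$ under $K_v^\times$.

\begin{lemma}\label{lem:local}
We have $O'_v(y)=\kappa_vO_v(y)$, where
\[
\kappa_v=\begin{cases}-1&\text{if }v\mid\fn^-,\\ \chi_2(\varpi_v)&\text{if }v\mid\fc_1,\\ \chi_1(\varpi_v)\chi_2(-1)&\text{if }v\mid\fc_2,\\ 1&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
Let $\fp$ be the maximal ideal of $\OO_v$. We identify the vertices of the tree of $\PGL_2(F_v)$ with the balls in $F_v$. The line $\mathcal A$ from $0$ to $\infty$ has vertices $x_i=\fp^i$. The vertices at distance one from $\mathcal A$ are the balls $u(1+\fp)$. If $v\nmid\fn$, then $w_{\chi,v}$ is $x_i\mapsto\chi(\varpi_v)^i$ for unramified $\chi$, and $u(1+\fp)\mapsto\chi(u)$ for ramified $\chi$.

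The line $\gamma_y\mathcal A$ runs from $y$ to $1$, and $\gamma_y^{-1}\mathcal A$ runs from $-y$ to $-1$. Each projects onto the segment of $\mathcal A$ between $x_{v(y)}$ and $x_0$, and each has distance
\[
d(y)=v(1-y)-\min(0,v(y))
\]
from $\mathcal A$. Recall also that an element $\gamma$ moves every vertex a distance congruent to $v(\N\gamma)$ modulo $2$, and that $\N\gamma_y=1-y$.

\smallskip
\emph{Case 1: $v$ splits in $K$.} There is an isomorphism $B_v\cong M_2(F_v)$ that makes $K_v$ diagonal and $R_v$ the standard Eichler order. As $\chi_1=\chi_2$ on $F_v^\times$, the functions $w_{K,v}$, $w_{\chi_1,v}$, $w_{\chi_2,v}$ coincide. So do the two sums.

\smallskip
\emph{Case 2: $v$ is inert and $v\nmid\fn$.} Put $\epsilon=\chi_1(\varpi_v)=-\chi_2(\varpi_v)$. The kernel of $t_v$ is a function $f$ of the distance. We have $R_v=\OO_{K_v}\oplus\OO_{K_v}j$ with $j^2=1$, so $y$ is an invariant of $B_v$ exactly when $v(y)$ is even. A primitive $\gamma\in R_v$ moves the base vertex by $v(\N\gamma)=d(y)$. Hence $O_v(y)=\epsilon^{d(y)}f(d(y))$ for $v(y)$ even. On the other side, with $d_{ii'}=\operatorname{dist}(x_i,\gamma_yx_{i'})$,
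\[
O'_v(y)=\sum_{i,i'}(-1)^{i'}\epsilon^{d_{ii'}}f(d_{ii'}).
\]
Let $I$ be the interval between $0$ and $v(y)$. Summing first over $i$, we find
\[
\sum_{i,i'}(-1)^{i'}X^{d_{ii'}}=\frac{1+X}{1-X}\,X^{d(y)}\sum_{i'}(-1)^{i'}X^{\operatorname{dist}(i',I)}.
\]
The last sum is $0$ if $v(y)$ is odd, and $1-\frac{2X}{1+X}=\frac{1-X}{1+X}$ if $v(y)$ is even. This gives $O_v'=O_v$.

\smallskip
\emph{Case 3: $v\mid\fn^-$.} Here $B_v$ is a division algebra, and its invariants are the $y$ of odd valuation. The set $\XX_v$ has two points, which $\gamma$ fixes exactly when $v(\N\gamma)$ is even, that is, when $v(y)>0$. So $O_v(y)$ is $1$ if $v(y)$ is odd and positive, and $0$ otherwise.

In the split setting, $\XX_v$ is the set of oriented edges, and $w_{\chi,v}$ gives the edge $(x_i,x_{i-1})$ the weight $\chi(\varpi_v)^i$. The oriented lines $\mathcal A$ and $\gamma_y\mathcal A$ have an oriented edge in common only if $n=v(y)>0$. In that case $\gamma_y$ fixes $x_0,\dots,x_n$, and $O_v'(y)=\sum_{i=1}^n(-1)^i$. Thus $O'_v=-O_v$.

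\smallskip
\emph{Case 4: $v$ ramifies in $K$.} Here $v$ is odd. Let $\chi$ be the one of $\chi_1,\chi_2$ that is unramified at $v$, and put $\epsilon=\chi(\varpi_v)$. Identify $B_v$ with $\operatorname{End}_{F_v}(K_v)=K_v\oplus K_vj$, where $j$ is conjugation, in such a way that $R_v=\operatorname{End}(\OO_{K_v})$. The invariants of $B_v$ are the $y$ with $\eta(y)=1$. Let $\Pi$ be a uniformizer of $K_v$ with $\overline\Pi=-\Pi$. The function $w_{K,v}$ takes the values $1$ and $\epsilon$ on the two vertices $\OO_{K_v}$ and $\Pi\OO_{K_v}$. So $\chi(\N\gamma)\langle w_{K,v},\gamma w_{K,v}\rangle$ counts how many of these two lattices $\gamma$ takes to a fractional ideal of $K_v$. We claim that
\begin{equation}\label{eq:ram}
\chi(\N\gamma)\langle w_{K,v},\gamma w_{K,v}\rangle=m(y):=\max(2-d(y),0).
\end{equation}
Multiplying by an element of $K_v^\times$, we may take $\gamma=a+bj$ with $a,b$ integral and one of them a unit. Then $v(\N\gamma)=d(y)$. If this is $0$, then $\gamma$ preserves both lattices. Otherwise exactly one of $a+b$ and $a-b$ is a unit, and conjugating by $\Pi$ we may assume that it is $a+b$. We have $\gamma(1)=a+b$ and $\gamma(\Pi)=(a-b)\Pi$. So $\gamma\OO_{K_v}$ is a proper sublattice of $\OO_{K_v}$ containing a unit, and it is not an ideal. The lattice $\gamma(\Pi\OO_{K_v})$ lies in $\Pi^2\OO_{K_v}$ with colength $d(y)-1$ and contains a generator of that ideal. It is an ideal exactly when $d(y)=1$. This proves \eqref{eq:ram}.

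Now consider a line with ends $cy$ and $c$. Its vertices at distance one from $\mathcal A$ are $cy(1+\fp)$ and $c(1+\fp)$ if $d(y)=0$. These two coincide if $d(y)=1$, and there are none if $d(y)\ge2$. Hence the sum of $\eta(u)$ over the vertices $u(1+\fp)$ of this line is $\eta(c)m(y)$ if $\eta(y)=1$, and $0$ otherwise.

The vertex $u(1+\fp)$ has distance from $x_0$ congruent to $v(u)+1$ modulo $2$. It follows that
\[
\chi(1-y)\,\langle w_{\chi_1,v},\gamma_yw_{\chi_2,v}\rangle=\epsilon\sum\eta(u),
\]
where the sum is over the vertices $u(1+\fp)$ of $\gamma_y\mathcal A$ if $v\mid\fc_1$, and of $\gamma_y^{-1}\mathcal A$ if $v\mid\fc_2$. These lines have $c=1$ and $c=-1$ respectively. If $v\mid\fc_2$, then $\chi=\chi_1$, and comparison with \eqref{eq:ram} finishes the proof. If $v\mid\fc_1$, we first multiply both formulas by $\eta(1-y)=\eta(\N\gamma)$, which turns $\chi=\chi_2$ into $\chi_1$.
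\end{proof}

\begin{proposition}\label{prop:global}
For all $t,t'\in\TT$ and $s>0$, we have $J_s(tZ_K,t'Z_K)=J_s(tZ_{\chi_1},t'Z_{\chi_2})$.
\end{proposition}
\begin{proof}
We first check that $\prod_v\kappa_v=1$. The number of primes dividing $\fn^-$ is even. The product of $\chi_{2,v}(-1)$ over $v\mid\fc_2$ is $1$, because $\chi_2$ is trivial on $F^\times$, unramified at the other primes, and trivial at infinity. Finally, let $\chi_i$ correspond to $F(\sqrt{D_i})$. The Hilbert symbol $(D_1,D_2)_v$ equals $\chi_2(\varpi_v)$ for $v\mid\fc_1$ and $\chi_1(\varpi_v)$ for $v\mid\fc_2$. At the other places it is $1$, since both extensions are unramified there. Hilbert reciprocity gives the claim.

By Proposition \ref{prop:unfold}, self-adjointness and linearity, we may assume that $t'=1$ and $t=\prod_vt_v$. Let $y\in F\setminus\{0,1\}$. As $\chi_1$ is trivial on $F^\times$, the coefficient of $k_s(y)$ on the right is $\prod_vO'_v(y)$. If $y$ is the invariant of an element of $B^\times$, the coefficient on the left is likewise $\prod_vO_v(y)$. If it is not, then by Hasse's norm theorem it fails to be an invariant of some $B_v$, and this product is zero. Lemma \ref{lem:local} shows that the coefficients agree.
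\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
By the Jacquet--Langlands correspondence \cite{JL}, every system of eigenvalues in $H_1(Y_B,\C)$ occurs in $H_1(Y,\C)$. So $H_1(Y_B)_\fm$ is finite. The algebra $\TT$ acts on $H_1(Y)_\fm\oplus H_1(Y_B)_\fm$ through a finite ring $\overline\TT$, in which the elements outside $\fm$ become units. Choose a finite set $\mathcal T\subset\TT$ mapping onto $\overline\TT$.

For $M=Y$ and $M=Y_B$, the quotient of $H_1^\BM(M)$ by $H_1^\BM(M)[\fm^\infty]$ is finitely generated and vanishes at $\fm$. Choose $e\in\TT\setminus\fm$ killing both quotients, choose an auxiliary $\pi_1$, and put
\[
u=(T_{\pi_1}-\pi_1-\bar\pi_1)\,e\ \notin\fm .
\]
For $t\in\mathcal T$, consider the cycles
\[
Z=tuZ_{\chi_1},\quad Z''=uZ_{\chi_2}\quad\text{on }Y,\qquad W=tuZ_K,\quad W''=uZ_K\quad\text{on }Y_B .
\]
Their classes are killed by a power of $\fm$, and Lemma \ref{lem:primitive} provides primitives for all four. Let $A_Z$ and $A_W$ be those of $Z$ and $W$.

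As $t$ runs through $\mathcal T$, the ends of these cycles form a finite set of torsion points of $E$. Since $\fm$ is non-Eisenstein, we can choose an auxiliary $\pi_2$ that fixes all these points and such that $T_{\pi_2}$ occurs neither in $u$ nor in an element of $\mathcal T$. Put
\[
Z'=(T_{\pi_2}-2)Z'',\qquad W'=(T_{\pi_2}-2)W''.
\]
By Lemma \ref{lem:cusp}, these cycles again have tame normal primitives.

We check that the cycles to be paired have no geodesic in common. A geodesic $\ell\times\{x\}$ of any of our cycles determines the conjugate of $T$ with axis $\ell$. At a prime $v\nmid\fn$ where this torus splits, we may measure the distance from $x_v$ to the line of the torus in the tree.

On $Y$, take $v\mid\fc_1\fc_2$. The distance is $1$ for all geodesics of one of $Z_{\chi_1},Z_{\chi_2}$, and $0$ for all geodesics of the other. The operators in $\TT$ do not change $x_v$. So $Z$ shares no geodesic with $Z''$ or $Z'$, and in particular $Z$ and $Z''$ have disjoint ends.

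On $Y_B$, take $v=(\pi_2)$. Both characters are trivial at $v$, so $v$ splits in $K$ and $w_{K,v}$ is the indicator function of the line of $T$. Then $(T_v-2)w_{K,v}$ is the indicator function of the vertices at distance one from this line. So the distance is $0$ for the geodesics of $W$ and $1$ for those of $W'$.

We may now apply Propositions \ref{prop:gauss} and \ref{prop:global}, which give an equality of real numbers:
\[
\int_{W'}A_W=-\int_0^\infty J_s(W,W')\,ds=-\int_0^\infty J_s(Z,Z')\,ds=\int_{Z'}A_Z .
\]
Reduce it modulo $\Lambda$ using Proposition \ref{prop:link}. With $u'=u^2(T_{\pi_2}-2)$, we obtain
\[
\lk_{Y_B}(tu'z_K,z_K)=\lk_Y(tu'z_{\chi_1},z_{\chi_2})\qquad(t\in\mathcal T).
\]
As $u'$ is a unit of $\overline\TT$, the elements $tu'$ exhaust $\overline\TT$. This proves the theorem.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor:square} and \ref{cor:JL}}
\begin{proof}[Proof of Corollary \ref{cor:square}]
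Let $g$ generate $H_1(Y)_\fm$, and write $z_K=ag$ and $z_{\chi_i}=l_ig$ with $a,l_1,l_2\in\TT$. By Theorem \ref{main}, $\lk((a^2-l_1l_2)g,tg)=0$ for all $t\in\TT$. The linking form is perfect, so $(a^2-l_1l_2)g=0$. Apply $\varphi$ and multiply by $\varphi(g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:JL}]
(1) The module $H_1(Y)_\fm$ is cyclic over a local ring and $\varphi(z_{\chi_i})\ne0$, so each $z_{\chi_i}$ generates it. Suppose that $tz_K=0$. Theorem \ref{main} gives $\lk(tz_{\chi_1},t'z_{\chi_2})=0$ for all $t'\in\TT$, whence $tz_{\chi_1}=0$. Therefore $z_K\mapsto z_{\chi_1}$ defines a surjection from the submodule $\TT z_K\subseteq H_1(Y_B)_\fm$ onto $H_1(Y)_\fm$.

(2) In the same way, $z_K$ generates the non-zero module $H_1(Y_B)_\fm$. So $\lk(tz_K,z_K)\neq0$ for some $t\in\TT$. If $H_1(Y)_\fm$ were zero, then Theorem \ref{main} would apply and contradict this. Hence $H_1(Y)/\fm H_1(Y)\neq0$, and $Y$ carries an eigenclass with the eigenvalues of $\psi$. Scholze's theorem \cite{Scholze} attaches a representation $\rho$ as stated to every system of eigenvalues in the mod $p$ cohomology of $\GL_2$ over $F$.
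\end{proof}

\begin{thebibliography}{99}
\bibitem{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.
\bibitem{CV} F. Calegari and A. Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque \textbf{409} (2019).
\bibitem{CGT} J. Cheeger, M. Gromov, and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.
\bibitem{Chernoff} P. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.
\bibitem{Christensen} M. B. Christensen, \emph{Linking numbers and non-holomorphic Siegel modular forms}, preprint, 2024.
\bibitem{Dombrowsky} C. Dombrowsky, \emph{Central values of $L$-functions of twisted modular forms and local polynomials}, arXiv:2602.01950.
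\bibitem{EGKR} S. Ehlen, P. Guerzhoy, B. Kane, and L. Rolen, \emph{Central $L$-values of elliptic curves and local polynomials}, Proc. Lond. Math. Soc. \textbf{120} (2020), 742--769.
\bibitem{Harris} B. Harris, \emph{Cycle pairings and the heat equation}, Topology \textbf{32} (1993), 225--238.
\bibitem{Jacquet} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 185--229.
\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. \textbf{114}, Springer, 1970.
\bibitem{Kohnen} W. Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. \textbf{271} (1985), 237--268.
\bibitem{MMRW} J. Males, A. Mono, L. Rolen, and I. Wagner, \emph{Central $L$-values of newforms and local polynomials}, preprint, 2023.
\bibitem{Popa} A. Popa, \emph{Central values of Rankin $L$-series over real quadratic fields}, Compos. Math. \textbf{142} (2006), 811--866.
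\bibitem{Scholze} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015), 945--1066.
\bibitem{Sengun} M. H. \c{S}eng\"un, \emph{On the integral cohomology of Bianchi groups}, Exp. Math. \textbf{20} (2011), 487--505.
\bibitem{Tunnell} J. Tunnell, \emph{A classical Diophantine problem and modular forms of weight $3/2$}, Invent. Math. \textbf{72} (1983), 323--334.
\bibitem{Waldspurger} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.
\end{thebibliography}
\end{document}
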